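\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bnu}{\boldsymbol\nu}
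\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Arbitrarily many quadric cones]{Local solubility and prime values\\ for arbitrarily many quadric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 11N32, 11B30, 11N37}

\begin{document}

\begin{abstract}
Let $Q_1,\dots,Q_R$ be integral quadratic forms of rank at least five that define cones, no vertex being contained in another. We prove the Loughran--Rome--Sofos asymptotic for the number of soluble fibres of the generalised Ch\^atelet variety $y_1^2-Dy_2^2=Q_1\cdots Q_R$, and the Bateman--Horn asymptotic for the simultaneous prime values of the $Q_i$. The number of variables is unrelated to $R$: six suffice for every $R$. Both results come from a generalised von Neumann theorem for quadratic forms, which we prove by concatenating box norms over rational reflections.
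\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Serre \cite{Se} asked how many conics in a family have a rational point, and there is now a precise conjectural answer \cite{LS,LRS}. If the discriminant of the family is $f_1\cdots f_R$, this is a question about the simultaneous factorisation of the values of the $f_i$, as is the Bateman--Horn conjecture. The work of Green, Tao and Ziegler makes it possible to treat any number of linear forms in two variables. For non-linear forms the general tool is the circle method, and it needs the number of variables to grow with $R$. We remove this dependence for quadratic forms with vanishing determinant.

\subsection*{Counting result}
The \emph{vertex} of a quadratic form in $\Z[x_0,\dots,x_n]$ is the kernel in $\Q^{n+1}$ of its matrix. We call quadratic forms $Q_1,\dots,Q_R\in\Z[x_0,\dots,x_n]$, with vertices $V_1,\dots,V_R$, a \emph{system of cones} if
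\begin{equation}\label{eq:hyp}
\operatorname{rank}Q_i\ge5\ \text{ for all } i,\qquad V_j\not\subseteq V_i\ \text{ for all } i\ne j .
\end{equation}
Fix a square-free integer $D\ne1$. Give $\P^n(\Q)$ the height $\max_i|x_i|^{n+1}$, where the $x_i$ are coprime integer coordinates. Let $\cN(B)$ be the number of points $x$ of height at most $B$ for which
\begin{equation}\label{eq:chatelet}
y_1^2-Dy_2^2=Q_1(x)\cdots Q_R(x)
\end{equation}
has a solution $(y_1,y_2)\in\Q^2$.

For $T\ge2|D|$ let $S_T$ consist of $\infty$ and the primes up to $T$. A point $(x_v)$ of $[-1,1]^{n+1}\times\prod_{p\le T}\Z_p^{n+1}$ at which no $Q_i$ vanishes gives a matrix of Hilbert symbols $(D,Q_i(x_v))_v$, indexed by $i\le R$ and $v\in S_T$. Let $\Omega_T$ be the set of points for which every row and every column of this matrix has product $1$. Using the usual Lebesgue and Haar measures, put
\[
\gamma_T=\vol(\Omega_T)\prod_{p\le T}\Big(1-\frac1p\Big)^{-R/2}.
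\]

\begin{theorem}\label{thm:main}
Let $Q_1,\dots,Q_R$ be a system of cones. Then $\gamma=\lim_{T\to\infty}\gamma_T$ exists, and as $B\to\infty$,
\[
\cN(B)=\bigg(\frac{\gamma}{2\zeta(n+1)}\Big(\frac{2(n+1)}{\pi}\Big)^{R/2}+o(1)\bigg)\frac{B}{(\log B)^{R/2}} .
\]
We have $\gamma>0$ if and only if $\Omega_T\neq\varnothing$ for all large $T$. In particular, if \eqref{eq:chatelet} has one rational solution with non-zero right-hand side, then its rational solutions are Zariski dense.
\end{theorem}

\begin{remark}[Leading constant]
The constant is the one predicted in \cite[Conjecture 3.8]{LRS}; see \S\ref{s:constant}.
\end{remark}

\begin{remark}[Number of variables]
Destagnol, Lyczak and Sofos \cite[Theorem 1.1]{DLS} proved the same formula for quadratic forms defining a smooth complete intersection in more than $9R$ variables. Six variables are enough for \eqref{eq:hyp}, whatever the value of $R$. Indeed, one can take
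\[
Q_i=q_i(x_1-a_{i1}x_0,\dots,x_5-a_{i5}x_0)
\]
with arbitrary non-singular quinary forms $q_i$ and arbitrary distinct points $a_i\in\Z^5$. For $|x|\le P$ the vector $(Q_i(x))_i$ then takes $O(P^6)$ values in a box with about $P^{2R}$ integer points, so the value set can be arbitrarily sparse.
\end{remark}

\begin{remark}[Scope]
For $R\ge2$, the hypothesis \eqref{eq:hyp} amounts to the single equation $\det Q_i=0$ for each form, together with open conditions when the corank is one. The proof uses both the vertices and the orthogonal groups. It does not cover arbitrarily many non-singular quadrics, or forms of higher degree.
\end{remark}

\subsection{Averages of arithmetic functions over values of many quadratic forms}
The main analytic result is Theorem~\ref{thm:tool}. It implies that for a system of cones the sum
\[
\sum_{|x|\le P}g_1(Q_1(x))\cdots g_R(Q_R(x))
\]
is small as soon as one of the functions $g_i$ has a small Gowers norm. The dependence is polynomial, up to a factor $\log P$, and this allows us to take functions with logarithmically sparse support. We record two further applications. Let $\Lambda$ be the von Mangoldt function, extended by zero to the non-positive integers, and put
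\[
\nu_p=p^{-n-1}\#\{x\in\F_p^{n+1}:Q_1(x)\cdots Q_R(x)=0\}.
\]

\begin{theorem}[Bateman--Horn for systems of cones]\label{thm:BH}
Let $Q_1,\dots,Q_R$ be a system of cones and let $\cB\subseteq[-1,1]^{n+1}$ be a product of intervals. For every $A>0$ and $P\ge2$,
\[
\frac1{P^{n+1}}\sum_{x\in\Z^{n+1}\cap P\cB}\ \prod_{i=1}^R\Lambda(Q_i(x))
=\vol\{x\in\cB:\min_iQ_i(x)>0\}\prod_p\frac{1-\nu_p}{(1-1/p)^R}+O\big((\log P)^{-A}\big).
\]
\end{theorem}

\begin{theorem}[Chowla for systems of cones]\label{thm:chowla}
Under the same hypotheses,
\[
\sum_{\substack{x\in\Z^{n+1}\cap P\cB\\ Q_1(x)\cdots Q_R(x)\ne0}}\ \prod_{i=1}^R\mu(|Q_i(x)|)\ll \frac{P^{n+1}}{(\log P)^{A}} .
\]
\end{theorem}

\subsection{Reflecting the vertices}
The function $g_j(Q_j(x))$ is constant along the vertex of $Q_j$. So the Cauchy--Schwarz inequality removes $g_2,\dots,g_R$ and leaves a box norm of $g_1\circ Q_1$ along $R-1$ directions. When $R$ is large these directions span the whole space, and no free variable remains with which to continue.

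However, $g_1\circ Q_1$ is invariant under the orthogonal group of $Q_1$. The box norm therefore stays large when the directions are moved by a rational reflection. We construct many reflections that are integral on one and the same residue class. Concatenating the resulting norms enlarges each direction to a space of dimension three. Each such space meets a fixed subspace of codimension two, so we can move all the directions into that subspace. The two variables set free in this way reduce the problem to a linear one.

\subsection{Proving Theorem~\ref{thm:main} by moving small factors}
To apply Theorem~\ref{thm:tool} we need a Gowers-uniform approximation to the set of norms, saving any power of the logarithm. We derive it in \S\ref{s:uniform} from Leng's theorem for the primes, with no further use of nilsequences. We use a norm, comparable to the Gowers norm, on which Dirichlet convolution acts boundedly. In this norm a small factor can be taken out of one variable of a divisor sum and put into the other. Repeating this reduces a divisor sum of any length to a short one.

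\subsection{Previous results}
The upper bound in Theorem~\ref{thm:main}, up to a constant, is due to Serre \cite{Se}. Sofos \cite{So} proved the matching lower bound for conic bundles over $\P^1$ with discriminant of degree at most three, and Loughran and Matthiesen \cite{LM} did so for any number of non-split fibres over rational points. Families over toric bases are treated in \cite{MSSW}. Our starting point is \cite{DLS}, which proves analogues of Theorems~\ref{thm:main}, \ref{thm:BH} and \ref{thm:chowla} for $R$ forms of any degree $d$ in more than $R(d2^d+1)$ variables.

Simultaneous prime values of arbitrarily many polynomials in a fixed number of variables have been counted for linear forms \cite{GT,GTZ}, for linear forms over number fields \cite{Kai}, and for polynomial progressions, which share a linear variable \cite{TZ2,MTW}. Building on Green and Sawhney \cite{GS}, Achenjang and Woo \cite{AW} recently added one definite binary quadratic form to any number of linear forms.

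Concatenation theorems were introduced by Tao and Ziegler \cite{TZ1}. Polynomial bounds were obtained by Peluse and Prendiville \cite{PP}, Kuca \cite{Ku}, and Kravitz, Kuca and Leng \cite{KKL}. Lemma~\ref{lem:concat} and its proof come from the last two papers. The use of concatenation to count prime values of a quadratic form goes back to \cite{GS}, where the family of box norms arises from a Type II sum. Gowers uniformity of sets of norms, in a qualitative form, is due to Matthiesen \cite{Ma}.

\begin{notation}
We write $|x|$ for the maximum norm and $\E$ for an average. All functions are real-valued. For $s\ge2$ and finitely supported $f:\Z\to\R$ put
\[
U_s(f)=\sum_{m\in\Z}\ \sum_{h\in\Z^s}\ \prod_{\omega\in\{0,1\}^s}f(m+\omega\cdot h).
\]
This is the $2^s$-th power of the unnormalised Gowers norm. Implied constants may depend on the forms, on $D$, and on fixed parameters such as $s$ and $A$. From \S\ref{s:uniform} onwards they are ineffective, because Siegel's theorem is used.
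\end{notation}

\section{The Gowers norm tool}\label{s:tool}

\subsection{A generalised von Neumann theorem}

\begin{theorem}\label{thm:tool}
Let $Q\in\Z[x_0,\dots,x_n]$ be a quadratic form of rank at least $5$, let $v_1,\dots,v_k\in\Z^{n+1}$ lie outside its vertex, and let $C_0\ge1$. There are $s=s(k)\ge2$ and $c>0$ with the following property. Let $P\ge2$, let $g:\Z\to[-1,1]$ be supported in $[-C_0P^2,C_0P^2]$, and let $F_j:\Z^{n+1}\to[-1,1]$ satisfy $F_j(x+v_j)=F_j(x)$. Then
\begin{equation}\label{eq:tool}
\frac1{P^{n+1}}\sum_{|x|\le P}g(Q(x))\prod_{j=1}^kF_j(x)\ll(\log P)\Big(\frac{U_s(g)}{P^{2s+2}}\Big)^{c}+P^{-c}.
\end{equation}
The number $c$ and the implied constant depend only on $Q$, the $v_j$ and $C_0$.
\end{theorem}

\begin{corollary}\label{cor:tool}
Let $Q_1,\dots,Q_R$ be a system of cones and let $C_0\ge1$. There are $s\ge2$ and $c>0$ with the following property. If $g_1,\dots,g_R:\Z\to[-1,1]$ are supported in $[-C_0P^2,C_0P^2]$, then for every product of intervals $\cB\subseteq[-1,1]^{n+1}$ and every residue class $a$ modulo $W$,
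\[
\frac1{P^{n+1}}\sum_{\substack{x\in P\cB\\ x\equiv a\ (\mathrm{mod}\ W)}}\prod_{i=1}^Rg_i(Q_i(x))\ll(\log P)\min_i\Big(\frac{U_s(g_i)}{P^{2s+2}}\Big)^{c}+P^{-c}.
\]
\end{corollary}

\begin{proof}
Fix $i$. For $j\ne i$ the function $g_j\circ Q_j$ is invariant under an integer vector of $V_j\setminus V_i$. The conditions on $x$ form a product of functions of a single coordinate. Each of these is invariant under an integer vector outside $V_i$, since $V_i$ contains no hyperplane. Now apply Theorem~\ref{thm:tool} to $Q_i$.
\end{proof}

\subsection{Box averages}
Let $\bmu=(\mu_1,\dots,\mu_k)$ be a non-empty list of finitely supported probability measures on $\Z^r$. For $f:\Z^r\to\R$ and $x\in\Z^r$ put
\[
\square(f;x;\bmu)=\E\prod_{\omega\in\{0,1\}^k}f(x+h_1^{\omega_1}+\dots+h_k^{\omega_k}),
\]
where the $h_j^0,h_j^1$ are independent with law $\mu_j$. This is an average of squares, so it is non-negative. Suppose that $|b_j|\le1$ and that $b_j(h_1,\dots,h_k)$ does not depend on $h_j$. Then $k$ applications of the Cauchy--Schwarz inequality give
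\begin{equation}\label{eq:box}
\Big|\E_{h_j\sim\mu_j}\,f(x+h_1+\dots+h_k)\prod_{j=1}^kb_j(h)\Big|^{2^k}\le\square(f;x;\bmu).
\end{equation}
For finitely supported $f$ let $\square(f;\bmu)=\sum_x\square(f;x;\bmu)$. Write $\Delta_hf(x)=f(x)f(x+h)$, and let $\widetilde\mu_j$ be the law of $h_j^1-h_j^0$. Then
\begin{equation}\label{eq:diff}
\square(f;\bmu)=\sum_{h_1,\dots,h_k}\widetilde\mu_1(h_1)\cdots\widetilde\mu_k(h_k)\sum_x\Delta_{h_1}\cdots\Delta_{h_k}f(x).
\end{equation}
In particular, $\square(f;\bmu)\le\#\supp f$ when $|f|\le1$.

\begin{lemma}\label{lem:mono}
\textup{(i)} If $r=1$ and $s\ge2$, then $\square(f;\mu_1,\dots,\mu_s)\le U_s(f)\prod_j\max\mu_j$.

\textup{(ii)} If $|f|\le1$ and $\|\mu*\mu'-\mu\|_1\le\xi$, then $\square(f;\mu,\bnu)\le\square(f;\mu',\bnu)+2\xi\,\#\supp f$.
\end{lemma}

\begin{proof}
In \eqref{eq:diff}, the sum over $x$ and any one variable $h_i$ is non-negative, whether $h_i$ carries the weight $\widetilde\mu_i$ or a constant weight. We may therefore replace the weights $\widetilde\mu_j$ by their upper bounds $\max\mu_j$, one at a time. This proves (i).

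The quantity $\square(f;\mu,\bnu)$ is an average of expressions $\|\mu*F\|_2^2$ with $|F|\le1$ and $\supp F\subseteq\supp f$. Replacing $\mu$ by $\mu*\mu'$ changes each of them by at most $2\xi\,\#\supp f$. Since $\|\mu*\mu'*F\|_2\le\|\mu'*F\|_2$, we obtain (ii).
\end{proof}

\begin{lemma}[Concatenation \cite{Ku,KKL}]\label{lem:concat}
Let $i$ run over a finite probability space and let $L\ge1$. Suppose that $f:\Z^r\to[-1,1]$ and the measures $\mu_{1,i},\dots,\mu_{k,i}$ are supported in $[-L,L]^r$, and that
\[
\E_i\,\square(f;\mu_{1,i},\dots,\mu_{k,i})\ge\delta L^r .
\]
Then $\E_{i_1,\dots,i_{2^k}}\square(f;\bnu)\gg_{k,r}\delta^{O_k(1)}L^r$, where the indices are independent and $\bnu$ is a list of at least $k$ measures of the form $\mu_{j,i_a}*\mu_{j,i_b}$ with $a\ne b$. The list of triples $(j,a,b)$ depends only on $k$.
\end{lemma}

\begin{proof}
Reduction modulo $\lceil20L\rceil$ changes none of the sums \eqref{eq:diff} that occur. So we work in a finite group, and in this proof we normalise sums over $x$ to be averages. We claim that if the lists $\bnu_i$ have length $t\ge0$, then
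\begin{equation}\label{eq:onestep}
\big(\E_i\,\square(f;\mu_i,\bnu_i)\big)^{2^{2t+1}}\le\E_{i,i'}\,\square(f;\mu_i*\mu_{i'},\bnu_i,\bnu_{i'}).
\end{equation}
By \eqref{eq:diff} we have $\square(f;\mu_i,\bnu_i)=\E_xf(x)\Psi_i(x)$, where
\[
\Psi_i(x)=\E_{h\sim\widetilde\mu_i}\,\E_{u\sim\widetilde{\bnu}_i}\,f(x+h)\prod_{\omega\in\{0,1\}^t\setminus\{0\}}\Delta_hf(x+\omega\cdot u).
\]
Hence $(\E_i\square(f;\mu_i,\bnu_i))^2\le\E_{i,i'}\E_x\Psi_i(x)\Psi_{i'}(x)$. For $t=0$ this is \eqref{eq:onestep}. For $t\ge1$, fix $i,i'$ and the two shifts $h,h'$, and put $F(x)=f(x+h)f(x+h')$. Write each of the remaining $2t$ shifts as $u_l=u_l^1-u_l^0$, and replace $x$ by $x+\sum_lu_l^0$. Every factor other than $F$ is then independent of some $u_l^0$. By \eqref{eq:box} and H\"older's inequality, the average is at most $\square(F;\bnu_i,\bnu_{i'})^{2^{-2t}}$. Since $F$ is a translate of $\Delta_{h'-h}f$, averaging over $h,h',i,i'$ proves the claim.

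Now consider an average of $\square(f;\cdot)$ over independent indices $i_a$, in which each entry is either \emph{simple}, of the form $\mu_{j,i_a}$, or of the required form. Choose an index $i_a$ that has a simple entry, and fix the other indices. Use \eqref{eq:diff} to difference $f$ along all entries that do not involve $i_a$. Apply \eqref{eq:onestep} to the differenced function and the remaining entries, with a simple entry as $\mu_i$, and then average using Jensen's inequality. This replaces $i_a$ by two indices, each with one simple entry fewer, and it does not change the simple entries of the other indices. After $2^k-1$ steps no simple entry is left.
\end{proof}

\subsection{A family of reflections}
In this subsection $Q$ is a non-singular integral quadratic form in $r\ge5$ variables. Write $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$, and let $d_Q$ be the absolute value of the determinant of this bilinear form. Fix $w_0\in\Z^r$ with $q:=Q(w_0)\ne0$. For a prime $p$ and $w\in\Z^r$ with $Q(w)=qp$, put
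\[
\tau_wx=qx-\frac{\langle x,w\rangle}{p}\,w .
\]
This is $q$ times the reflection in $w$, so
\begin{equation}\label{eq:refl}
Q(\tau_wx)=q^2Q(x),\qquad\langle\tau_wx,w\rangle=-q\langle x,w\rangle .
\end{equation}

\begin{lemma}\label{lem:refl}
Fix non-zero $v_1,\dots,v_k\in\Z^r$ and put $\eta=1/(16r)$. For every large prime $p\equiv1\pmod{8d_Q}$ there is a set $\cW$ of vectors $w\in\Z^r$ with $Q(w)=qp$ and $|w|\ll p^{1/2}$, such that:
\begin{enumerate}
\item[(i)] $\#\cW\gg p^{3/2}$;
\item[(ii)] each $w\in\cW$ is proportional modulo $p$ to $O(1)$ elements of $\cW$;
\item[(iii)] if the plane $\Pi$ is spanned by two integer vectors of size $O(p^2)$, then for each $j$ there are $O(p^{1/2-\eta})$ vectors $w\in\cW$ with $\tau_wv_j\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $Q(w)=qp$ has the solution $\sqrt p\,w_0$ over $\R$, and over $\Z_\ell$ for $\ell\mid2d_Q$. The corresponding local densities are therefore bounded below independently of $p$. At the other primes $\ell$, the non-singular solutions modulo $\ell$ give a positive lower bound of the form $1+O(\ell^{-3/2})$. By Birch's theorem \cite{Bi} there are $\gg p^{r/2-1}$ solutions with $|w|\le2|w_0|p^{1/2}$.

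We shall use Pila's theorem \cite{Pi}: an irreducible affine variety of dimension $e$ and degree $2$ in $\mathbb A^r$ has $O_{r,\epsilon}(Y^{e-1/2+\epsilon})$ integer points of size at most $Y$. The restriction of $Q$ to a hyperplane has rank at least $3$, so each hyperplane contains $O(p^{r/2-5/4+\epsilon})$ of our solutions. Let $\cW$ be the set of solutions such that
\begin{equation}\label{eq:generic}
\langle w,u\rangle\ne0\quad\text{for all }u\in\Z^r\text{ with }0<|u|\le p^{2\eta}.
\end{equation}
We have discarded $O(p^{r/2-9/8+\epsilon})$ solutions, and (i) follows.

If $w'$ is proportional to $w$ modulo $p$, then the coordinates of $w\wedge w'$ are multiples of $p$ of size $O(p)$. Thus $w'$ lies on one of $O(1)$ lines parallel to $w$. Each of them contains at most two solutions, because $Q(w)\ne0$. This proves (ii).

For (iii), write $v=v_j$ and suppose that $\tau_wv\in\Pi$. By \eqref{eq:generic} we have $\langle v,w\rangle\ne0$, so $w\in\Pi+\Q v$. We claim that $w$ lies in one of $O(p^\epsilon)$ translates of $\Pi$. This is clear if $v\in\Pi$. Otherwise there is an integral linear form $\lambda$, with coefficients of size $p^{O(1)}$, that vanishes on $\Pi$ but not at $v$. Then
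\[
\langle v,w\rangle\lambda(w)=pq\lambda(v),
\]
so $\lambda(w)$ takes $O(p^\epsilon)$ values by the divisor bound. This proves the claim.

The polynomial $Q-qp$ does not vanish identically on $w+\Pi$, since by \eqref{eq:refl} its derivative at $w$ in the direction $\tau_wv$ is non-zero. Its zero set there is an irreducible conic or a union of at most two lines. A conic contains $O(p^{1/4+\epsilon})$ points of $\cW$. If a line in the zero set contains two points of $\cW$, then its primitive direction vector is orthogonal to them, and so has size greater than $p^{2\eta}$. Such a line contains $O(p^{1/2-2\eta})$ points of $\cW$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tool}}
By repeating a direction we may assume that $k\ge2$. Let $\delta>0$ be the absolute value of the left-hand side of \eqref{eq:tool}. The quotient of $\Z^{n+1}$ by the integer points of the vertex is isomorphic to $\Z^r$ with $r\ge5$, and $Q$ induces a non-singular form on it. We apply Lemma~\ref{lem:refl} to this form and the images of the $v_j$, with a prime $p\asymp(C/\delta)^C$, where $C$ is a large constant.

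In Steps 1--3 the implied constants and the exponents $O(1)$ do not depend on $C$. Relative errors that are a fixed negative power of $p$ may therefore be ignored there. We may assume that $P$ exceeds any given power of $p$, since otherwise $\delta\ll P^{-c}$. We write $[u]_H$ for the law of $tu$, where $t$ is uniform on the integers in $[1,H]$.

\subsubsection*{Step 1: removing the $F_j$}
Put $H=P/p^3$. In \eqref{eq:tool} replace $x$ by $x+p^2\sum_jt_jv_j$ and average over $1\le t_j\le H$. This changes the left-hand side by $O(1/p)$. The factor $F_j$ does not depend on $t_j$, so \eqref{eq:box} and H\"older's inequality apply. The resulting box averages are non-negative and depend only on $x$ modulo the vertex. Passing to the quotient, we obtain
\begin{equation}\label{eq:step1}
\sum_{x\in\Z^r,\ |x|\ll P}\square\big(g\circ Q;x;[p^2v_1]_H,\dots,[p^2v_k]_H\big)\gg\delta^{O(1)}P^r .
\end{equation}

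\subsubsection*{Step 2: reflecting}
Put
\[
\cW_x=\{w\in\cW:p\mid\langle x,w\rangle\},\qquad\theta(x)=p\,\#\cW_x/\#\cW .
\]
The function $\theta$ has period $p$ and mean $1$. The conditions $p\mid\langle x,w\rangle$ and $p\mid\langle x,w'\rangle$ are independent unless $w$ and $w'$ are proportional modulo $p$. By Lemma~\ref{lem:refl}(i) and (ii), the variance of $\theta$ is $O(p/\#\cW)=O(p^{-1/2})$. Hence \eqref{eq:step1} remains true when the weight $\theta(x)$ is inserted.

Define $g'(q^2m)=g(m)$, and let $g'$ vanish off $q^2\Z$. Then $U_s(g')=U_s(g)$ for every $s$. Put $G=g'\circ Q$ and
\[
u_{j,w}=p^2\tau_wv_j,\qquad\bmu_w=([u_{1,w}]_H,\dots,[u_{k,w}]_H).
\]
The vectors $u_{j,w}$ lie in $p\Z^r$ and have size $O(p^2)$. If $w\in\cW_x$, then $y=\tau_wx$ is integral and $|y|\ll|x|$. By \eqref{eq:refl} we have $w\in\cW_y$, and the summand in \eqref{eq:step1} equals $\square(G;y;\bmu_w)$. Since $\tau_w$ is injective, there is a constant $C_1$ such that
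\[
\sum_{|y|\le C_1P}\theta(y)\,\E_{w\in\cW_y}\square(G;y;\bmu_w)\gg\delta^{O(1)}P^r .
\]
For $a\in(\Z/p\Z)^r$, let $G_a$ be the restriction of $G$ to the points $y\equiv a$ with $|y|\le2C_1P$. Then
\[
\E_a\,\theta(a)\,\E_{w\in\cW_a}\square(G_a;\bmu_w)\gg\delta^{O(1)}(P/p)^r .
\]
Here $\square(G_a;\bmu_w)\ll(P/p)^r$ and $\E_a\theta(a)=1$. We discard the classes for which either $\theta(a)$ or the inner average is small. This leaves a class $a$ with
\begin{equation}\label{eq:step2}
\#\cW_a\gg\delta^{O(1)}p^{1/2},\qquad\E_{w\in\cW_a}\square(G_a;\bmu_w)\gg\delta^{O(1)}(P/p)^r .
\end{equation}

\subsubsection*{Step 3: moving the directions into codimension two}
Apply Lemma~\ref{lem:concat} twice to the function $y\mapsto G_a(a+py)$, with $L\asymp P/p$. This gives
\begin{equation}\label{eq:step3}
\E\,\square(G_a;\nu_1,\dots,\nu_K)\gg\delta^{O(1)}(P/p)^r ,
\end{equation}
where $K\ge2$ depends only on $k$. Each $\nu_l$ has the form
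\[
[u_{j,w_1}]_H*[u_{j,w_2}]_H*[u_{j,w_3}]_H*[u_{j,w_4}]_H,
\]
with $w_1,\dots,w_4$ independent and uniform in $\cW_a$. By Lemma~\ref{lem:refl}(iii) and \eqref{eq:step2}, the vectors $u_{j,w_1},u_{j,w_2},u_{j,w_3}$ are linearly dependent with probability $O(\delta^{-O(1)}p^{-\eta})$. We can therefore fix all the vectors $w$ so that these triples are independent for every $l$, and so that \eqref{eq:step3} holds without the average.

Fix orthogonal vectors $e_1,e_2\in\Z^r$ with $Q(e_1)Q(e_2)\ne0$, depending only on $Q$, and let $E$ be their orthogonal complement. For each $l$, some non-trivial integer combination $u_l$ of the corresponding triple lies in $E$ and has coefficients $O(p^4)$. Thus $u_l\in E\cap p\Z^r$ and $0<|u_l|\ll p^6$.

Put $H'=P/p^8$ and $\bnu'=([u_1]_{H'},\dots,[u_K]_{H'})$. Since $\|\nu_l*[u_l]_{H'}-\nu_l\|_1\ll1/p$, Lemma~\ref{lem:mono}(ii) gives $\square(G_a;\bnu')\gg\delta^{O(1)}(P/p)^r$. Now $\square(G_a;y;\bnu')$ vanishes unless $y\equiv a$. It equals $\square(G;y;\bnu')$ or $0$ unless $y$ is within $O(P/p^2)$ of the boundary of the cube $|y|\le2C_1P$. Therefore
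\begin{equation}\label{eq:step3b}
\sum_{|y|\ll P}\square(G;y;\bnu')\gg p^{-O(1)}P^r .
\end{equation}

\subsubsection*{Step 4: making the value of $Q$ a free variable}
From now on, $X\gtrsim Y$ means $X\gg(p\log P)^{-O(1)}Y$. The restriction of $Q$ to $E$ is non-singular and $K\ll1$. Hence there is $e\in E\cap\Z^r$ with $|e|\ll1$ and $\langle e,u_l\rangle\ne0$ for all $l$. By \eqref{eq:step3b} and averaging, there is $y_0$ with $|y_0|\ll P$ and
\[
\sum_{1\le t,t_1,t_2\le P}\square(G;y_0+te+t_1e_1+t_2e_2;\bnu')\gtrsim P^3 .
\]
Let $z_\omega=\sum_lh_l^{\omega_l}u_l$ for $\omega\in\{0,1\}^K$, where the integers $h_l^0,h_l^1$ are independent and uniform in $[1,H']$. Since $z_\omega\in E$, the summand equals
\[
\beta(m,t):=\E\prod_\omega g'\big(m+t\langle e,z_\omega\rangle+\langle y_0,z_\omega\rangle+Q(z_\omega)\big)
\]
with $m=Q(y_0+te+t_1e_1+t_2e_2)$. For all integers $m$ and $t$ the number $\beta(m,t)$ is a box average, so it lies in $[0,1]$.

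For fixed $t$, two pairs $(t_1,t_2)$ and $(t_1',t_2')$ give the same value of $m$ exactly when
\[
\sum_{i=1}^2(t_i-t_i')\big(Q(e_i)(t_i+t_i')+\langle y_0,e_i\rangle\big)=0 .
\]
This has $O(P^2\log P)$ solutions, because $ab+cd=0$ has that many solutions of size $O(P)$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:step4}
\sum_{1\le t\le P}\ \sum_{m\in\Z}\beta(m,t)\gtrsim P^3 .
\end{equation}

\subsubsection*{Step 5: the linear problem}
Put $\alpha_\omega=\langle e,z_\omega\rangle$. Inside the average defining $\beta$, replace $(m,t)$ by
\[
\Big(m-\sum_{\omega\ne0}\alpha_\omega t_\omega,\ t+\sum_{\omega\ne0}t_\omega\Big),\qquad1\le t_\omega\le H''.
\]
This changes the sum in \eqref{eq:step4} by $O(H''P^2)$, which is acceptable for some $H''\le P$ with $H''\gtrsim P$. For $\omega\ne0$, the factor indexed by $\omega$ no longer depends on $t_\omega$. By \eqref{eq:box} and H\"older's inequality,
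\[
\E\,\square\big(g';([\alpha_0-\alpha_\omega]_{H''})_{\omega\ne0}\big)\gtrsim P^2 .
\]
We have $|\alpha_0-\alpha_\omega|\le P$, so Lemma~\ref{lem:concat} applies with $L\asymp P^2$. It gives
\[
\E\,\square(g';\lambda_1,\dots,\lambda_s)\gtrsim P^2,
\]
where $s\ge2$ depends only on $k$. Each $\lambda_l$ equals $[\alpha]_{H''}*[\alpha']_{H''}$ for two independent copies $\alpha,\alpha'$ of some $\alpha_0-\alpha_\omega$.

As $\langle e,u_l\rangle\ne0$ for all $l$, the variable $\alpha$ takes any given value with probability $O(1/H')$. For $1/P\le\xi\le1$, there are $O(\xi P^2)$ pairs in $[-P,P]^2$ with $|\alpha|\le\xi P$ or $\gcd(\alpha,\alpha')\ge1/\xi$. These events therefore have probability $O(\xi p^{16})$. Take $\xi$ to be a large negative power of $p\log P$. We can then fix the random variables so that none of these events occurs and $\square(g';\lambda_1,\dots,\lambda_s)\gtrsim P^2$.

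Now $|\alpha|/\gcd(\alpha,\alpha')\ge\xi^2P$, so each integer has $O(\xi^{-2})$ representations $\alpha t+\alpha't'$ with $1\le t,t'\le H''$. Thus $\max\lambda_l\ll(\xi H'')^{-2}$, and Lemma~\ref{lem:mono}(i) gives $U_s(g)=U_s(g')\gtrsim P^{2s+2}$. Since $p\ll\delta^{-C}$, this is \eqref{eq:tool}.\qed

\section{Uniformity and other analytic lemmas}\label{s:uniform}

In this section $*$ denotes Dirichlet convolution, and $\delta_a$ is the indicator function of $\{a\}$. Fix $s\ge2$, let $N$ be large, and put
\[
\cL=\log N,\quad z=e^{\cL^{1/100}},\quad Y_0=e^{\cL^{1/5}},\quad Y_1=e^{\cL^{1/3}},\quad Y_2=e^{\cL^{1/2}},\quad\vartheta=2^{-s-3}.
\]
A quantity is \emph{negligible} if it is $O_A(\cL^{-A})$ for every $A$. A positive integer is \emph{rough} if it has no prime factor $p\le z$. For $y\ge2$ and $m\ge1$, let $\Lambda_y(m)=\prod_{p\le y}(1-1/p)^{-1}$ if $m$ has no prime factor $p\le y$, and let $\Lambda_y(m)=0$ otherwise. Put $\fv=\prod_{p\le z}(1-1/p)$. For the fundamental lemma of the sieve we refer to \cite[Chapter 6]{FI}.

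\subsection{A norm adapted to convolution}
Let $\cD$ be the set of functions $\Psi:\Z\to[-1,1]$ with the following property: the function $\Psi(m_1+\dots+m_s)$ on $\Z^s$ is a convex combination of products $b_1\cdots b_s$, where $|b_j|\le1$ and $b_j$ does not depend on $m_j$. For finitely supported $f:\N\to\R$ put
\[
\|f\|=\sup_{\Psi\in\cD}\Big|\sum_mf(m)\Psi(m)\Big| .
\]
This is a variant of the usual cut norm. Clearly $|\sum_mf(m)|\le\|f\|\le\|f\|_1$.

\begin{lemma}\label{lem:norm}
Let $f$ be supported in $[1,X]$.
\begin{enumerate}
\item[(i)] We have $\|c*f\|\le\|c\|_1\|f\|$ for every finitely supported $c:\N\to\R$.
\item[(ii)] If $|\psi|\le1$ and $\psi$ has period $M$, then $\|\psi f\|\le M\|f\|$.
\item[(iii)] We have $\|f\|\ll X(U_s(f)/X^{s+1})^{2^{-s}}$. If $|f|\le1$, then $U_s(f)\ll X^s\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Psi\in\cD$, then $m\mapsto\Psi(am)$ is in $\cD$ for every $a$. This gives (i). For (ii), the identity
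\[
M^{-1}\psi(m_1+\dots+m_s)=\E_{a\bmod M}\,\one_{m_1\equiv a}\,\psi(a+m_2+\dots+m_s)
\]
shows that $M^{-1}\psi\Psi\in\cD$.

For the first bound in (iii), write $m=x+h_1+\dots+h_s$ and average over $1\le h_j\le X$. Then apply \eqref{eq:box}, H\"older's inequality in $x$, and Lemma~\ref{lem:mono}(i). For the second, regard $f$ as a function modulo $M=\lceil5X\rceil$, and put
\[
\Psi(m)=\E_{h\in(\Z/M\Z)^s}\prod_{\omega\ne0}f(m+\omega\cdot h).
\]
Substituting $h_j-m_j$ for $h_j$ in $\Psi(m_1+\dots+m_s)$ shows that $\Psi\in\cD$. Finally, $U_s(f)=M^s\sum_{m\le X}f(m)\Psi(m)$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $Y_0\le X\le N^2$, and let $c_\ell\in[-1,1]$ be supported on rough integers $\ell\le X^\vartheta$. Put
\[
f(m)=\one_{[1,X]}(m)\Lambda_z(m)\sum_\ell c_\ell\Big(\one_{\ell\mid m}-\frac1\ell\Big).
\]
Then $\|f\|/X$ is negligible, uniformly in $X$ and the $c_\ell$.
\end{lemma}

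\begin{proof}
Let $\lambda_d$ be the upper bound weights of the fundamental lemma for the primes up to $z$, with level $X^\vartheta$. Put $\sigma(m)=\sum_{d\mid m}\lambda_d$, and let $f'$ be $f$ with $\Lambda_z$ replaced by $\sigma$. We have $\sigma(\ell m)=\sigma(m)$ for rough $\ell$, so the fundamental lemma shows that $\|f-f'/\fv\|_1/X$ is negligible. By Lemma~\ref{lem:norm}(iii), it suffices to show that $U_s(f')/X^{s+1}$ is negligible.

Write $m_\omega=m+\omega\cdot h$ and expand the sums over $d_\omega$ and $\ell_\omega$. There are at most $X^{1/4}$ terms. Each is the sum of a bounded function of period at most $X^{1/4}$ over the lattice points $(m,h)$ of a convex body of diameter $O(X)$. Hence
\[
\frac{U_s(f')}{X^{s+1}}\ll X^{-1/2}+\bigg|\sum_{(\ell_\omega)}\E\prod_\omega c_{\ell_\omega}\sigma(m_\omega)\Big(\one_{\ell_\omega\mid m_\omega}-\frac1{\ell_\omega}\Big)\bigg| ,
\]
where the average is over $(m,h)\in\widehat\Z^{s+1}$. By the Chinese remainder theorem, a term vanishes if the $\ell_\omega$ are pairwise coprime. In every other term, a prime $p>z$ divides two of them.

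Put $\tau_X(m)=\prod_{p\le X}(1+v_p(m))$. Each moment of $\tau_X$ is $\ll\cL^{O(1)}$. The remaining terms contribute
\[
\ll\cL^{O(1)}\sum_{p>z}\ \sum_{\omega'\ne\omega''}\E\Big(\one_{p\mid m_{\omega'}}+\frac1p\Big)\Big(\one_{p\mid m_{\omega''}}+\frac1p\Big)\prod_\omega\tau_X(m_\omega)^2 .
\]
The variables $m_{\omega'}$ and $m_{\omega''}$ are independent. H\"older's inequality with exponents $3/2$ and $3$ therefore gives the bound $\cL^{O(1)}\sum_{p>z}p^{-4/3}$, which is negligible.
\end{proof}

\subsection{Primes}
The deep input is the following theorem, which rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. It is \cite[Theorem 6]{Le}, with the Siegel correction removed by means of \cite[Theorem 2.5]{TT} and Siegel's theorem; see also \cite[\S4]{MTW}.

\begin{theorem}[Leng]\label{thm:leng}
Let $X\ge3$ and $y=\exp((\log X)^{1/10})$. Let $f$ be either $\mu\one_{[1,X]}$ or $(\Lambda-\Lambda_y)\one_{[1,X]}$. Then $U_s(f)\ll_{s,A}X^{s+1}(\log X)^{-A}$ for every $A>0$.
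\end{theorem}

\begin{corollary}\label{cor:primes}
For $Y_0\le X\le N^2$, the quantity $\|(\Lambda-\Lambda_z)\one_{[1,X]}\|/X$ is negligible.
\end{corollary}

\begin{proof}
We have $y\ge z$. Let $c_\ell$ be the upper bound weights of the fundamental lemma for the primes in $(z,y]$, with level $X^\vartheta$, and put $\fv'=\prod_{z<p\le y}(1-1/p)$. Then $\sum_\ell c_\ell/\ell-\fv'$ is negligible. So is the mean of $|\fv'\Lambda_y(m)-\Lambda_z(m)\sum_{\ell\mid m}c_\ell|$ over $m\le X$. By Lemma~\ref{lem:short}, $\|(\Lambda_y-\Lambda_z)\one_{[1,X]}\|/X$ is negligible. Now use Theorem~\ref{thm:leng} and Lemma~\ref{lem:norm}(iii).
\end{proof}

\subsection{Moving small factors}
Let $\chi$ be the character of $\Q(\sqrt D)$, and put $\rho=(1+\chi)\Lambda_z$. The support $\cR$ of $\rho$ is closed under multiplication. We have $0\le\rho\le\cL$, and $\rho(am)=\rho(m)$ for $a\in\cR$. Let $\varpi$ be the indicator function of the primes in $\cR$.

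Combine Corollary~\ref{cor:primes} and Lemma~\ref{lem:short} with Lemma~\ref{lem:norm}(ii) and the prime number theorem in progressions. We find a negligible $\varepsilon=\varepsilon(N)\ge1/z$ such that, for $Y_0\le X\le N^2$,
\begin{gather}
\big\|(2\varpi\log-\rho)\one_{[1,X]}\big\|\le\varepsilon X,\qquad\Big|\sum_{m\le X}\rho(m)-X\Big|\le\varepsilon X,\label{eq:a}\\
\Big\|\rho\one_{[1,X]}\sum_{\ell\in\cR,\ \ell\le X^\vartheta}c_\ell\Big(\one_{\ell\Z}-\frac1\ell\Big)\Big\|\le\varepsilon X\quad\text{whenever }|c_\ell|\le1.\label{eq:c}
\end{gather}
The next lemma extends \eqref{eq:c} to prime divisors that are almost as large as $X$.

\begin{lemma}\label{lem:move}
Let $Y_2\le X\le2N$, let $J\subseteq[1,X/Y_2]$ be an interval, and let $\phi:J\to[0,1]$ be monotonic. Then
\[
\frac1X\Big\|\rho\one_{[1,X]}\sum_{p\in J}\varpi(p)\phi(p)\Big(\one_{p\Z}-\frac1p\Big)\Big\|
\]
is negligible, uniformly in $X$, $J$ and $\phi$.
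\end{lemma}

\begin{proof}
Write $f\approx f'$ if $\|f-f'\|/X$ is negligible. By dyadic subdivision and partial summation, we may take $J=(K,\lambda K]$ with $1\le\lambda\le2$, and replace $\phi(p)$ by $2\log p$. If $K\le Y_1$, then \eqref{eq:c} applies. So assume that $K>Y_1$.

For any function $c$ supported on $\cR\cap J$ we have
\[
\rho\one_{[1,X]}\sum_ac(a)\one_{a\Z}=\sum_{b\le X/K}\rho(b)\,\delta_b*\big(c\one_{[1,X/b]}\big).
\]
By \eqref{eq:a} and Lemma~\ref{lem:norm}(i), we may therefore replace the weight $2\varpi\log$ by $\rho$. Also, $\sum_{a\in J}c(a)/a-\log\lambda$ is negligible for both weights. It remains to prove that
\begin{equation}\label{eq:Phi}
\Phi(K):=\sum_{K<a\le\lambda K}\ \sum_{b\le X/a}\rho(a)\rho(b)\,\delta_{ab}\approx(\log\lambda)\,\rho\one_{[1,X]}\qquad(Y_1\le K\le X/Y_2).
\end{equation}
For $K\le Y_0Y_1$ this follows from \eqref{eq:c}. So it suffices to show that $\Phi(K)\approx\Phi(KY_0)$ uniformly in this range, since this step has to be repeated at most $\cL$ times.

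Let $I=\cR\cap(Y_0,(1+\sqrt\varepsilon)Y_0]$ and $\sigma=\sum_{\ell\in I}1/\ell$, and put $\alpha=\sigma^{-1}\one_I$. By \eqref{eq:a} we have $\sigma\gg\sqrt\varepsilon/\cL$. For $Y_1\le Y\le N^2$, the bound \eqref{eq:c} gives
\[
\Big\|\sum_{\ell\in I}\delta_\ell*\big(\rho\one_{[1,Y/\ell]}\big)-\sigma\rho\one_{[1,Y]}\Big\|\le\varepsilon Y .
\]
Replacing $Y/\ell$ by $Y/Y_0$ costs $O(\sigma\sqrt\varepsilon\cL Y)$ in $\ell^1$. Hence
\begin{equation}\label{eq:alpha}
\big\|\alpha*\big(\rho\one_{[1,Y/Y_0]}\big)-\rho\one_{[1,Y]}\big\|\ll\sqrt\varepsilon\,\cL\,Y .
\end{equation}
Now consider the function
\[
\Phi'=\alpha*\sum_{K<a\le\lambda K}\ \sum_{b\le X/(aY_0)}\rho(a)\rho(b)\,\delta_{ab}.
\]
Fix $a$, and apply \eqref{eq:alpha} with $Y=X/a$ to the sum over $b$. By Lemma~\ref{lem:norm}(i) this gives $\|\Phi'-\Phi(K)\|\ll\sqrt\varepsilon\cL^2X$. Alternatively, fix $b<X/(KY_0)$, and apply \eqref{eq:alpha} to the sum over $a$, with $Y=KY_0$ and with $Y=\min(\lambda KY_0,X/b)$. This gives $\|\Phi'-\Phi(KY_0)\|\ll\sqrt\varepsilon\cL^2X$. Hence $\Phi(K)\approx\Phi(KY_0)$, and \eqref{eq:Phi} follows.
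\end{proof}

\subsection{Products of split primes}
Let $h$ be the indicator function of the positive integers whose prime factors all lie in $\cR$.

\begin{proposition}\label{prop:model}
Fix $A>0$. There is a function $\kappa:\N\to[0,1]$ such that, uniformly for $m,X\in[N^{1/2},N]$,
\[
\kappa(m)=(1+o(1))\Big(\frac{\fv}{\pi\log m}\Big)^{1/2},\qquad\big\|(h-\kappa\rho)\one_{[1,X]}\big\|\ll X\cL^{-A}.
\]
\end{proposition}

\begin{proof}
Put $\theta=\cL^{-A-1}$, and cover $(N^{1/3},N]$ by consecutive intervals $I=(Y,(1+\theta)Y]$. On each $I$ let $\kappa$ be the mean $\kappa_I$ of $h$ over $I$. Elsewhere let $\kappa=0$.

We first evaluate $\kappa_I$. Let $h_0$ be the indicator function of the integers composed of primes with $\chi(p)=1$. Its Dirichlet series is $(\zeta(u)L(u,\chi))^{1/2}$ times an Euler product that converges absolutely for $\Re u>1/2$. By the Selberg--Delange method \cite[Chapter II.5]{Te}, the sum $\sum_{m\le Y}h_0(m)$ has a full asymptotic expansion in the functions $Y(\log Y)^{-1/2-j}$, $j\ge0$. The leading coefficient is
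\[
c_0=\pi^{-1/2}\prod_p(1-1/p)^{1/2}(1-h_0(p)/p)^{-1}.
\]
Hence, for $d\le\exp(\cL^{1/10})$,
\[
\sum_{m\in I,\ d\mid m}h_0(m)=\frac{h_0(d)}d\,\frac{c_0|I|}{\sqrt{\log Y}}\big(1+O(\cL^{-9/10})\big).
\]
Sifting by the primes up to $z$ with the fundamental lemma, we obtain
\[
\kappa_I\sim\frac{c_0}{\sqrt{\log Y}}\prod_{p\le z}\Big(1-\frac{h_0(p)}p\Big)\sim\Big(\frac{\fv}{\pi\log Y}\Big)^{1/2}.
\]

For the second assertion, let $P^+(d)$ be the largest prime factor of $d$, with $P^+(1)=1$. Given $I$, call $d$ \emph{admissible} if $h(d)=1$ and $d\max(P^+(d),Y_2)\le Y$. Define $h'$ on $I$ by
\[
h'\one_I=\sum_{d\text{ admissible}}\delta_d*(\varpi\one_{I/d}).
\]
The prime in $I/d$ exceeds $P^+(d)$, so $0\le h'\le h$. If $h'(m)<h(m)$, then either $P^+(m)\le2Y_2$, or $m$ is divisible by a product of primes $pp'$ with $Y_2\le p\le p'\le(1+\theta)p$. Integers of the first kind have negligible density by Rankin's bound. Therefore
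\begin{equation}\label{eq:bad}
\sum_{N^{1/3}<m\le X}(h(m)-h'(m))\ll\theta\cL X .
\end{equation}
By \eqref{eq:a}, we may replace $\varpi$ on $I/d$ by $\phi(d)\rho$, where $\phi(d)=1/(2\log(Y/d))$. Lemma~\ref{lem:norm}(i) then gives
\begin{equation}\label{eq:hprime}
\Big\|h'\one_I-\rho\one_I\sum_{d\text{ admissible}}\phi(d)\one_{d\Z}\Big\|\ll\theta|I| .
\end{equation}

Next we replace $\one_{d\Z}$ by $1/d$. List the prime factors of $d$ in increasing order, with multiplicity. For each position in the list write $d=apb$, where $p$ is the prime in that position and $a$ is the product of the earlier ones. Summing over the positions gives the telescoping identity
\[
\one_{d\Z}-\frac1d=\sum\frac1b\Big(\one_{ap\Z}-\frac1p\one_{a\Z}\Big).
\]
Now sum over admissible $d$. For fixed $a$ and $b$, the prime $p$ runs over the primes of $\cR$ in an interval $J\subseteq[1,Y/(aY_2)]$, and $\phi(apb)$ is monotonic in $p$. The contribution of $a$ and $b$ is
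\[
\frac1b\,\delta_a*\Big(\rho\one_{I/a}\sum_{p\in J}\varpi(p)\phi(apb)\Big(\one_{p\Z}-\frac1p\Big)\Big).
\]
By Lemma~\ref{lem:move}, its norm is a negligible multiple of $Y/(ab)$. We sum over $a,b\le Y$ and use \eqref{eq:hprime}. This gives $\|(h'-\kappa_I'\rho)\one_I\|\ll\theta|I|$, where $\kappa_I'=\sum_d\phi(d)/d\ll\cL$.

Testing this against $\Psi=1$ and using \eqref{eq:a}, we get $|\kappa_I-\kappa'_I|\,|I|\ll\theta|I|+\sum_I(h-h')$. Hence
\[
\|(h-\kappa_I\rho)\one_I\|\ll\theta|I|+\sum_{m\in I}(h(m)-h'(m)).
\]
Finally we sum over the intervals $I\subseteq[1,X]$, use \eqref{eq:bad}, and bound the rest of $[1,X]$ trivially.
\end{proof}

\section{Proof of the asymptotics}\label{s:proof}

\subsection{Preliminary estimates}
Put $F=Q_1\cdots Q_R$. Choose $C_0$ so that $|Q_i(x)|\le C_0|x|^2$ for all $i$. We use the notation of \S\ref{s:uniform} with $N=C_0P^2$, and with $s$ as in Corollary~\ref{cor:tool}.

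By \eqref{eq:hyp} the $Q_i$ are irreducible and pairwise non-proportional, so any two of them vanish together in codimension two. Since their ranks are at least $5$, it follows that
\begin{equation}\label{eq:local}
\nu_p=\frac Rp+O(p^{-2}),\qquad\vol\{x\in\Z_p^{n+1}:p^2\mid F(x)\}\ll p^{-2}.
\end{equation}
Birch's theorem \cite{Bi} gives, uniformly in $m$,
\begin{equation}\label{eq:reps}
\#\{|x|\le P:Q_i(x)=m\}\ll P^{n-1}.
\end{equation}

Let $\mathcal K$ be the part of a fixed box on which the $Q_i$ have prescribed signs. Its boundary lies in a hypersurface. So, for $d\le P$, each residue class modulo $d$ has $\vol(\mathcal K)(P/d)^{n+1}+O((P/d)^n)$ points in $P\mathcal K$. Let $W$ be fixed, and let $\mathcal P$ be a set of primes up to $z$ that do not divide $W$. The fundamental lemma shows that, up to a negligible error,
\begin{equation}\label{eq:sieve}
\frac{\#\{x\in P\mathcal K:x\equiv a\ (\mathrm{mod}\ W),\ p\nmid F(x)\text{ for all }p\in\mathcal P\}}{P^{n+1}}=\frac{\vol(\mathcal K)}{W^{n+1}}\prod_{p\in\mathcal P}(1-\nu_p).
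\end{equation}

\subsection{Proof of Theorems~\ref{thm:BH} and~\ref{thm:chowla}}
Theorem~\ref{thm:chowla} follows from Corollary~\ref{cor:tool} and Theorem~\ref{thm:leng}, after splitting the sum according to the sign of $Q_1(x)$.

For Theorem~\ref{thm:BH}, note that $\Lambda$ and $\Lambda_z$ take values in $[0,\cL]$ on $[1,N]$. By Corollary~\ref{cor:primes} and Lemma~\ref{lem:norm}(iii), the function $g=\cL^{-1}(\Lambda-\Lambda_z)\one_{[1,N]}$ has $U_s(g)/N^{s+1}$ negligible. Corollary~\ref{cor:tool} therefore lets us replace each $\Lambda$ by $\Lambda_z$ in turn, with a negligible error. By \eqref{eq:sieve}, the resulting average is the stated main term with the product restricted to $p\le z$. By \eqref{eq:local}, the product over $p>z$ is $1+O(1/z)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Call a prime $p$ \emph{inert} if $\chi(p)=-1$. Let $M(P)$ be the number of $x\in\Z^{n+1}$ with $|x|\le P$ such that $F(x)$ is a non-zero norm from $\Q(\sqrt D)$. Fix $T\ge2|D|$ so large that $\nu_p<1$ for $p>T$. Let $M_T(P)$ count the $x$ with $|x|\le P$ and $F(x)\ne0$ such that
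\[
(D,F(x))_v=1\ \text{ for all }v\in S_T,\qquad p\nmid F(x)\ \text{ for all inert }p>T .
\]

\begin{lemma}\label{lem:sandwich}
We have $0\le M(P)-M_T(P)\ll(T^{-1}+o(1))P^{n+1}\cL^{-R/2}$, with an implied constant independent of $T$.
\end{lemma}

\begin{proof}
For $p\nmid2D$ we have $(D,m)_p=\chi(p)^{v_p(m)}$. The lower bound thus follows from the Hasse--Minkowski theorem. If $x$ is counted by $M(P)$ but not by $M_T(P)$, then $p^2\mid F(x)$ for some $p>T$. Moreover, $v_\ell(F(x))\ne1$ for every odd inert prime $\ell$.

For a given $p\le\cL^R$ we apply the upper bound sieve, with the inert primes $\ell\ne p$ up to a small power of $P$. By \eqref{eq:local}, the number of such $x$ is $O(p^{-2}P^{n+1}\cL^{-R/2})$, which is satisfactory.

Suppose that $p>\cL^R$. Then either $p^2\mid Q_i(x)$ for some $i$, or $p$ divides two of the $Q_i(x)$. By \eqref{eq:reps}, the first case accounts for $O(P^{n+1}\cL^{-R})$ points in total. By the geometric sieve \cite[Theorem 3.3]{Bh}, the second accounts for $O(P^{n+1}\cL^{-R}+P^n)$ points.
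\end{proof}

Put
\[
\Pi_T=\prod_{p>T}\Big(1-\frac1p\Big)^{-R/2}\big(1-\nu_p\one_{p\text{ inert}}\big).
\]
By \eqref{eq:local} and the convergence of $\sum_p\chi(p)/p$, this product converges, it is positive, and it tends to $1$ as $T\to\infty$.

\begin{lemma}\label{lem:MT}
For fixed $T$ and $P\to\infty$,
\[
M_T(P)=\big(\gamma_T\Pi_T+o(1)\big)\Big(\frac2{\pi\log P}\Big)^{R/2}P^{n+1}.
\]
\end{lemma}

\begin{proof}
Let $b$ be the indicator function of the positive integers with no inert prime factor above $T$. Let $b_0$ be its restriction to integers composed of primes up to $z$. Then $b=b_0*h$. Take $\kappa$ from Proposition~\ref{prop:model} with $A$ large, and put $b^\sharp=b_0*(\kappa\rho)$. Thus $0\le b^\sharp\le\cL$. By Rankin's bound, $\sum1/d$ over the $d>Y_2$ composed of primes up to $z$ is negligible. Lemma~\ref{lem:norm}(i) therefore gives
\[
\|(b-b^\sharp)\one_{[1,N]}\|\ll N\cL^{-A}+\sum_{d\le Y_2}\|(h-\kappa\rho)\one_{[1,N/d]}\|\ll N\cL^{1-A}.
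\]
Let $W$ be a fixed power of $\prod_{p\le T}p$. Fix a class $a$ modulo $W$, and let $\mathcal K$ be the part of $[-1,1]^{n+1}$ on which the $Q_i$ have prescribed signs. By Lemma~\ref{lem:norm}(iii) and Corollary~\ref{cor:tool}, if $A$ is large enough then
\begin{equation}\label{eq:replace}
\sum_{\substack{x\in P\mathcal K\\x\equiv a\ (\mathrm{mod}\ W)}}\prod_ib(|Q_i(x)|)=\sum_{\substack{x\in P\mathcal K\\x\equiv a\ (\mathrm{mod}\ W)}}\prod_ib^\sharp(|Q_i(x)|)+O(P^{n+1}\cL^{-R}).
\end{equation}

Let $m\ne0$, and let $m^*$ be the largest rough divisor of $m$. If $m$ has an inert prime factor in $(T,z]$, then $b^\sharp(|m|)=0$. Otherwise $b^\sharp(|m|)=\kappa(m^*)(1+\chi(m^*))/\fv$, and the product formula gives
\[
\chi(m^*)=\prod_{p>T}(D,m)_p=\prod_{v\in S_T}(D,m)_v .
\]
We have $m^*\ge N/Y_2^2$ for all but a negligible proportion of $|m|\le N$. By \eqref{eq:reps}, the exceptional values may be ignored. For the other values, $\kappa(m^*)\sim(\fv/(\pi\cL))^{1/2}$. So the right-hand side of \eqref{eq:replace} equals
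\[
\frac{1+o(1)}{(\pi\fv\cL)^{R/2}}\ \sideset{}{'}\sum_x\ \prod_{i=1}^R\Big(1+\prod_{v\in S_T}(D,Q_i(x))_v\Big)+O(P^{n+1}\cL^{-R}).
\]
Here the sum is over the points counted in \eqref{eq:sieve}, with $\mathcal P$ the set of inert primes in $(T,z]$. Note that $\cL\sim2\log P$, and that
\[
\fv^{-R/2}\prod_{p\in\mathcal P}(1-\nu_p)\longrightarrow\Pi_T\prod_{p\le T}(1-1/p)^{-R/2}.
\]
In particular, each class $a$ contributes $O_T(W^{-n-1}P^{n+1}\cL^{-R/2})$ for large $P$.

Call a class \emph{decided} if all the symbols $(D,Q_i(x))_p$ with $p\le T$ are constant on it. As the exponent in $W$ grows, the proportion of undecided classes tends to zero. A decided class and a choice of signs determine the whole matrix of Hilbert symbols. The definition of $M_T(P)$ requires the product over $i$ to be $1$ for every $v$. The last summand is $2^R$ if the product over $v$ is $1$ for every $i$, and it vanishes otherwise. These are the conditions defining $\Omega_T$. We now sum over the classes and signs, use \eqref{eq:sieve}, let $P\to\infty$, and then let the exponent in $W$ tend to infinity.
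\end{proof}

By Lemmas~\ref{lem:sandwich} and~\ref{lem:MT}, the lower and upper limits of
\[
M(P)P^{-n-1}\Big(\frac{\pi\log P}{2}\Big)^{R/2}
\]
both lie between $\gamma_T\Pi_T$ and $\gamma_T\Pi_T+O(1/T)$, for every large $T$. Hence they coincide, and their common value is $\gamma=\lim\gamma_T$.

The points with $F(x)=0$ contribute $O(B^{n/(n+1)})$ to $\cN(B)$. By M\"obius inversion, the others contribute $\frac12\sum_d\mu(d)M(B^{1/(n+1)}/d)$. The terms with $d>(\log B)^R$ are $O(B(\log B)^{-R})$ in total. Inserting the asymptotic for $M$ in the remaining terms gives the formula of Theorem~\ref{thm:main}.

The set $\Omega_T$ is relatively open, and $\gamma\ge\gamma_T\Pi_T$ for large $T$. This proves the criterion for $\gamma>0$. Suppose finally that $x\in\Z^{n+1}$ and that $F(x)$ is a non-zero norm. Take $x_\infty=x/|x|$ and $x_p=x$. By the product formula, this is a point of $\Omega_T$ whenever $T$ exceeds the prime factors of $F(x)$. Thus $\gamma>0$, and the soluble fibres are too numerous to lie over a hypersurface. Since rational points are dense on each smooth soluble conic, they are Zariski dense on \eqref{eq:chatelet}.\qed

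\section{The leading constant}\label{s:constant}

\begin{proposition}
The asymptotic of Theorem~\ref{thm:main} agrees with \cite[Conjecture 3.8]{LRS} for a smooth proper model of \eqref{eq:chatelet} over $\P^n$.
\end{proposition}

\begin{proof}
We follow the computation for forms of even degree in \cite[\S5]{DLS}. It involves only the smooth fibres and the fibres in codimension one, so the vertices play no role.

The non-split fibres in codimension one lie over the $R$ geometrically irreducible divisors $Q_i=0$, and each consists of two lines conjugate over $\Q(\sqrt D)$. The predicted power of the logarithm is therefore $-R/2$, and the gamma factor is $\pi^{R/2}$. The effective cone constant is $1/(n+1)$, and the Fujita invariants contribute $((n+1)/2)^{R/2}$.

A subordinate Brauer class is determined, modulo constants, by its residues along these divisors, and each residue is $1$ or $D$. Every choice of residues is realised by a sum of the classes $(D,Q_i/x_0^2)$. So the subordinate Brauer group has order $2^R$ modulo constants.

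The two families of conditions defining $\Omega_T$ express local solubility and orthogonality to these classes. Passing to the affine cone as in \cite[\S5.3]{DLS}, the Tamagawa volume is thus $(n+1)\gamma/(2\zeta(n+1))$. The predicted constant is
\[
\frac1{n+1}\cdot\frac{2^R}{\pi^{R/2}}\cdot\frac{(n+1)\gamma}{2\zeta(n+1)}\cdot\Big(\frac{n+1}2\Big)^{R/2}
=\frac{\gamma}{2\zeta(n+1)}\Big(\frac{2(n+1)}\pi\Big)^{R/2}.\qedhere
\]
\end{proof}

\end{document}
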